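# Beyond single cycles in the Hurwitz existence problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song and Xu decided which branch data of rational functions are realizable when all but two of the partitions are single cycles. We prove that their criterion still holds when each single cycle may be replaced by an arbitrary partition moving at most $d/8$ of the $d$ sheets. This is optimal up to a factor of 4. We also prove that for covers of genus at least 20 and large degree no restriction is needed: the Riemann–Hurwitz condition is sufficient.

## 1. Introduction

For a partition $\lambda$ of $d$, let $\ell(\lambda)$ be its number of parts and put $v(\lambda)=d-\ell(\lambda)$. Let $s(\lambda)$ be the sum of the parts greater than 1, which is the number of sheets moved. A *hook* is a partition with at most one part greater than 1.

A *datum* of degree $d$ and genus $g\ge0$ is a list of partitions of $d$ with $\sum v(\lambda)=2d-2+2g$. It is *realizable* if it is the list of ramification profiles of a connected cover of $\mathbb P^1$. Equivalently, there are permutations of these cycle types with product 1 that generate a transitive group. Trivial partitions $(1^d)$ may be added or removed freely.

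### Known results

Write $\gcd(\alpha,\beta)$ for the gcd of all parts of $\alpha$ and $\beta$.

* **(K1)** (Song–Xu [SX]; Boccara [Bo] for $l=1$.) A genus 0 datum $(\alpha,\beta,\gamma_1,\dots,\gamma_l)$ in which every $\gamma_j$ is a hook is realizable if and only if
$$\text{every part of every }\gamma_j\text{ is at most }d/\gcd(\alpha,\beta).\tag{$*$}$$
* **(K2)** (Song–Xu–Ye [SXY]; [Bo] for $l=1$.) In genus $g\ge1$, every datum of this shape is realizable. This was conjectured in [SX].
* **(K3)** (Edmonds–Kulkarni–Stong [EKS, §5].) A datum is realizable if it contains $(d)$; or if it contains $(d-1,1)$ and at most one copy of $(2,\dots,2)$; or if $d\neq4$ and $g\ge (d-1)/2$.
* **(K4)** (Pakovich [Pa], Baroni–Petronio [BP].) The non-realizable data containing a partition of length two are classified. None has both $g\ge3$ and $d\ne4$.

More recently, Wei [W] treated genus 0 data whose number of branch points exceeds the least partition length by at least two. Song, Wen and Zhang [SWZ] proved that every datum of prime degree is realizable. We use neither result.

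### New results

**Theorem A.** *Let $(\alpha,\beta,\gamma_1,\dots,\gamma_l)$ be a datum of degree $d$ and genus 0. Assume one of the following:*

*(a) each $\gamma_j$ is a hook or satisfies $s(\gamma_j)\le d/8$;*

*(b) $\ell(\alpha)+\ell(\beta)\le d/8$, the $\gamma_j$ being arbitrary.*

*Then the datum is realizable if and only if $(*)$ holds.*

Part (a) strictly extends the main theorem (K1) of [SX]. The constant $1/8$ cannot be replaced by any constant greater than $1/2$. Indeed, for $R\ge3$ and $d=4R-4$, the datum
$$\alpha=(2^{2R-2}),\qquad \beta=(2R-1,2R-3),\qquad \gamma=(R,R,1^{2R-4})$$
satisfies $(*)$ and has $s(\gamma)=\ell(\alpha)+\ell(\beta)=d/2+2$, but it is not realizable [Pa].

The next theorem allows any number of partitions to move almost all the sheets.

**Theorem B.** *Let $p$ be a prime with $d/2<p<d$. A datum of degree $d$ and any genus is realizable if each of its partitions is a hook or has at least $d-p$ parts equal to 1.*

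In higher genus, the shape hypothesis can be removed altogether.

**Theorem C.** *There is a constant $d_0$ such that every datum of degree $d\ge d_0$ and genus $g\ge20$ is realizable. For even $d\ge d_0$, genus $g\ge15$ suffices.*

Together with (K3), this gives an **absolute constant $g_0$ such that every datum with $g\ge g_0$ and $d\ne4$ is realizable**. The previous general bound was $g\ge(d-1)/2$. Degree 4 must be excluded, since it has exceptions in every genus [EKS]. We do not compute $d_0$, and we do not claim that 8 and 20 are optimal.

Theorem A is proved combinatorially in §§2–4. Theorems B and C are proved in §§5–7 by attaching $p$ new sheets to a cover over $\mathbb C_p$. The idea of realizing data through wild reduction comes from [SWZ], which builds on Wewers [We] and Henrio [H]. Our gluing of annuli follows the approach of Brezner–Temkin [BT].

## 2. Merging partitions

Suppose that permutations of types $\lambda,\mu$ can have a product of type $\nu$. If the list obtained by replacing $\lambda,\mu$ with $\nu$ is realizable, then so is the original list. The next lemma refines [EKS, Lemma 4.2]; compare the forests in [L].

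**Lemma 2.1.** *Let $\lambda,\mu$ be nontrivial, with $v(\lambda)+v(\mu)<d$. They can be merged into a partition $\nu$ with*
$$v(\nu)=v(\lambda)+v(\mu),\qquad s(\nu)=\max\{s(\lambda),\,s(\mu),\,v(\nu)+1\}.$$
*In particular, either $\nu$ is a hook, or $s(\nu)$ is the value of $s$ on a non-hook among $\lambda,\mu$.*

*Proof.* Let $r,r'$ be the numbers of nontrivial cycles. We build a bipartite forest on these cycles, with each degree at most the length of the cycle, and with $E=\min\{r+r'-1,s(\lambda),s(\mu)\}$ edges. Recall that positive degrees on $E+1$ vertices that sum to $E$ in each colour are the degrees of a bipartite tree.

This settles the case $E=r+r'-1$. Otherwise, say $E=s(\mu)$. Form a tree on all cycles of $\mu$ and $v(\mu)+1$ cycles of $\lambda$, and leave the other cycles isolated. This is possible because the chosen cycles of $\lambda$ have total length at least $2v(\mu)+2\ge E$.

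Let adjacent cycles share one point, with no other overlaps. This uses $s(\lambda)+s(\mu)-E\le d$ points. The product is a single cycle on each component of the forest, which gives the formulas. ∎

**Lemma 2.2** (cf. [EKS, BP]). *Consider a datum with $d\ge3$ and at least four nontrivial partitions, any two of which satisfy $v(\lambda)+v(\mu)\ge d$. It is realizable if it contains at most one copy of $(2,\dots,2)$, or if $g\ge4$ and $d\ne4$.*

*Proof.* Two copies of $(2,\dots,2)$ merge into $(d/2,d/2)$, using the regular dihedral action. The genus drops by one, and (K4) applies.

Suppose there is at most one copy. Take any two partitions $\lambda,\mu$, and choose $\nu\in\{(d),(d-1,1)\}$ with $v(\nu)\equiv v(\lambda)+v(\mu)\pmod 2$. Then $(\lambda,\mu,\nu)$ is a datum. If its genus is 0, then $\ell(\lambda)+\ell(\mu)=d$, which forces $\gcd(\lambda,\mu)=1$. So it is realizable by (K1) or (K2), and we may merge $\lambda,\mu$ into $\nu$. The new list has even total branching at least $(d-2)+d$, and (K3) applies. ∎

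## 3. Two partitions with at most $d/8$ parts

**Proposition 3.1.** *A genus 0 datum $(\alpha,\beta,\gamma)$ is realizable if $\gcd(\alpha,\beta)=1$ and $d\ge8n$, where $n=\ell(\alpha)+\ell(\beta)$.*

A *weighted map* is a connected bipartite multigraph in the sphere with positive integer edge weights. The weight of a vertex is the sum of the weights of its edges. A face with $2c+2$ sides has *size* $c$. Replacing each edge of weight $w$ by $w$ parallel edges gives a dessin d'enfant.

Let $m_1+1\le\dots\le m_r+1$ be the parts of $\gamma$ greater than 1, so that $\sum m_i=n-2$. It suffices to find a weighted map with black weights $\alpha$, white weights $\beta$, and face sizes $m_1,\dots,m_r$. By (K1) we may assume $r\ge2$.

For one face, (K1) reads as follows (see [PZ, Theorem 3.1]). A list of $N$ coloured parts, with total $W$ in each colour and gcd $\kappa$, is the list of vertex weights of a weighted tree if and only if
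$$W/\kappa>N-2.\tag{1}$$

### Step 1. Ordering the parts

Call a part *small* if it is at most 4, and *large* otherwise. Each colour has a part at least 9. We order the large parts of each colour so that the following holds.

**(O)** If a collection consists of nonempty final segments of both orders and $\kappa$ divides all its members, then at most one member equals $\kappa$.

Fix a least large part $q$.

*Suppose some large part $y$ is not divisible by $q$.* Choose $y$ of the colour opposite to that of $q$, if possible. Put $y$ last in its colour. Put $q$ last in its colour, or just before $y$ if their colours agree. If the collection contains $q$, then $\kappa<q$. If it does not, then all members except $y$ are multiples of $q$, while $\kappa$ is not. So (O) holds.

*Suppose all large parts are multiples of $q$.* Since $\gcd(\alpha,\beta)=1$, there is a small part $z$. Take a part $y\ge9$ of the other colour. Delete $z$, replace $y$ by $y-z$, and put this large part last in its colour. Then (O) holds, because no divisor of $y-z$ is a multiple of $q$. Replace $m_r,n,d$ by $m_r-1,n-1,d-z$; we still have $d\ge8n$. At the end we shall restore $z$ as a leaf in the last face.

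**Observation.** *Take final segments of both orders and at most one further part. If the two colours have the same positive total, then (1) holds.*

Indeed, if (1) fails, then each colour has at least two entries, and at least four entries equal $\kappa$. This contradicts (O).

### Step 2. States and moves

A *state* $(\Pi;a,b;c_1,\dots,c_k)$ consists of a *pool* $\Pi$ of coloured parts, a black *root* $u$ of weight $a\ge1$, a white root $v$ of weight $b\ge1$, and integers $c_i\ge0$ whose sum is the number $|\Pi|$ of parts in the pool. Both colours, roots included, must have the same total $W$.

A *solution* of the state is a weighted map with these vertex weights and with faces $F_1,\dots,F_k$ of sizes $c_1,\dots,c_k$, such that:

* some edge $uv$ lies on $F_1$;
* if $k\ge2$, some edge of weight 1 separates $F_1$ from $F_2$.

We use the five moves below and their versions with the colours exchanged. The parts $x$ (black) and $y$ (white), where they occur, are removed from the pool.

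| Move | Condition | New roots | New sizes |
|---|---|---|---|
| L | $x<b$ | $a,\ b-x$ | $c_1-1,c_2,\dots$ |
| S | $a<b$ | $x,\ b-a$ | $c_1-1,c_2,\dots$ |
| T | $a=b\ge2$ | $x,\ y$ | $c_1-1,c_2-1,c_3,\dots$ |
| D | $c_1=0$ and $a,b\ge2$ | $a-1,\ b-1$ | $c_2,c_3,\dots$ |
| Q | $c_1=1$ and $b=a+1\ge3$ | $x-2,\ y-1$ | $c_2-1,c_3,\dots$ |

Whenever the result is a state, a solution of it gives a solution of the old state:

* **L, S.** Attach a leaf of weight $x$, respectively $a$, to the white root inside $F_1$.
* **T.** Replace the separating edge of weight 1 by a path through $v,u$ with weights $1,a-1,1$.
* **D.** Draw an edge of weight 1 alongside the root edge, inside the first face. The resulting bigon is the required $F_1$.
* **Q.** Draw a path alongside the root edge, inside the first face. It runs from the black root through $v,u$ to the white root, with weights $2,a-1,1$. The resulting quadrilateral is the required $F_1$.

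### Step 3. The algorithm

Start with the first large part of each colour as roots, all other parts in the pool, and $c_i=m_i$. Repeatedly apply the first applicable rule:

1. If $k\ge2$ and $c_1=0$, use D.
2. If the pool has a small part and $\min(a,b)\ge6$, use L with that part.
3. If $k\ge2$, use T when $a=b$, use Q when $|a-b|=1=c_1$, and use S otherwise. Take for $x,y$ the next large parts in their orders.

We check that every move is legal.

*Face sizes.* The inequalities $c_1\le\dots\le c_{k-1}\le c_k+1$ are preserved. Before a move other than D we have $c_1\ge1$. Hence T is followed by at most two consecutive moves D, and each of L, S, Q by at most one. Also $c_2\ge1$ whenever $k\ge2$, $c_1\ge1$ and $|\Pi|\ge2$, as T and Q require.

*Root weights.* The roots have the following lower bounds, in some order.

* After L: 2 and 6.
* After T: 5 and 5.
* After Q: 3 and 4.
* After S: 1 and 5, and even 2 and 5 if D comes next.

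So D is always legal, and $\max(a,b)\ge3$ throughout. The latter gives the weight conditions for T and Q.

*Availability of parts.* While a small part remains, the moves L, S, T, Q, together with the moves D that follow them, lower $W$ by at most $5,6,7,8$ respectively. Therefore
$$W\ge8|\Pi|+16\quad\text{as long as $\Pi$ has a small part.}\tag{2}$$
In that situation a root discarded by rule 3 has weight at most 6. The pool then has total greater than $4|\Pi|$ in that colour, so it contains a large part of that colour.

If no small part remains, we use the equality of the colour totals. For S with $a<b$, the pool contains a black part. For T and Q, the pool is nonempty and its colour totals differ by at most 1, so it contains both colours.

The algorithm thus stops at a state $(\Pi;a,b;c)$ with one face, in which either $\Pi$ has no small part or $\min(a,b)\le5$.

### Step 4. The last face

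If $\Pi$ is empty, a single edge is a solution.

Suppose $a\neq b$, say $a<b$. Adjoin a white part $b-a$ to $\Pi$. This list satisfies (1): by the Observation if $\Pi$ has no small part, and otherwise by (2), since $\kappa\le4$ and $a\le5$. Take a tree with these weights, and attach $u$ to the adjoined vertex by an edge of weight $a$.

Suppose finally that $a=b$ and $\Pi\ne\emptyset$. For the same reasons there is a tree $\mathcal T$ with weights $\Pi$. If it has an edge of weight $w<a$, replacing that edge by a path with weights $w,a-w,w$ gives a solution. So assume that all edges of $\mathcal T$ have weight at least $a$. We go back to the last move other than D and solve the state preceding it.

*The move was L.* Up to colours, that state has pool $\Pi\cup\{x\}$ and roots $a_0,a_0+x$, with $a_0\ge6$ and $x\le4$. Thus $a\ge5$, and $\Pi$ has no small part. Choose an edge of $\mathcal T$.

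* If the state has one face, lower this edge by $x$. Attach $v$ and $x$ to its ends by edges of weight $x$, and attach $u$ to $v$ by an edge of weight $a_0$.
* Otherwise the sizes are $(1,c)$. Lower the edge by 1 and draw alongside it a path through $v,u$ with weights $1,a_0-1,1$. Attach $x$ to $v$ as a leaf outside the new quadrilateral.

*The move was S, T or Q.* It produced equal roots. Put $e=x$ for S, $e=x=y$ for T, and $e=x-1=y$ for Q. Then $e\ge5$.

Some edge of $\mathcal T$ has weight $w\ne e$. Otherwise $\Pi$ has no small part, and $\Pi$ together with one part $e$ of each colour violates (1), contrary to the Observation.

If $w<e$, replace this edge by a path with weights $w,e-w,w$. If $w>e$, lower it by $e$ and attach a leaf of weight $e$ at each end. Either way, we obtain a tree with two new vertices of weight $e$, each incident to an edge of weight at least 3. Choose such an edge at the new white vertex for S and T, and at the new black vertex for Q.

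Now redo the move, choosing its pool parts so that the new roots are the ends of this edge. For Q, the new black vertex stands for the part $x=e+1$. After the subsequent moves D, the state is solved by our tree with the chosen edge lowered by 1 or 2.

In every case, undoing the moves solves the initial state.

It remains to restore $z$, if it was deleted in Step 1. The last large part of a colour is never discarded as a root, since rule 3 would need a later one. So it is a vertex of the tree from which the reconstruction starts. (In case L it lies in $\Pi$, which consists of large parts of both colours.) Every vertex of that tree stays on the last face, so $z$ can be attached there. This proves Proposition 3.1. ∎

## 4. Proof of Theorem A

Put $M=\sum v(\gamma_j)=\ell(\alpha)+\ell(\beta)-2$. We may assume $M>0$.

**Lemma 4.1.** *A genus 0 datum with $\gcd(\alpha,\beta)=1$ is realizable in each of these cases:*

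*(i) $M<d$, and $s(\gamma_j)\le M+1$ for all $j$;*

*(ii) $M\ge d$, and each $\gamma_j$ is a hook or has $s(\gamma_j)\le d/2$.*

*Proof.* In (i), Lemma 2.1 merges all the $\gamma_j$ into one hook, and (K1) applies.

In (ii), merge non-hooks among the $\gamma_j$ in pairs until at most one remains. This preserves the hypothesis. If none remains, apply (K1). If one remains, call it $\gamma$; it has a part 1. Since $v(\alpha)+v(\beta)=2d-2-M<d$, we can merge $\alpha,\beta$ into one partition $\delta$. Apply (K1) with $\delta,\gamma$ as the two arbitrary partitions. ∎

Let $k=\gcd(\alpha,\beta)$ and $D=d/k$. A rational function with zero orders $\alpha$ and pole orders $\beta$ has the form $F^k$ with $\deg F=D$. This proves that $(*)$ is necessary, as in [SX]. Now assume $(*)$.

*Case $k=1$.* If (b) holds, merge all the $\gamma_j$ and apply Proposition 3.1. Otherwise (a) holds, and each non-hook has $s(\gamma_j)\le d/8<M+2$. Hooks always satisfy $s(\gamma_j)\le M+1$. So Lemma 4.1 applies.

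*Case $k\ge2$.* We divide the nontrivial parts of each $\gamma_j$ into at most $k$ groups of sum at most $D$, and complete each group with 1's to a partition of $D$. Together with $\alpha/k$ and $\beta/k$, these form a genus 0 datum of degree $D$. Suppose it is realizable. Choose a realization $F$ with $\alpha/k,\beta/k$ over $0,\infty$, and with the groups of $\gamma_j$ over distinct $k$-th roots of $j$. Then $F^k$ realizes the original datum. It remains to choose the groups.

If $M<D$, split each $\gamma_j$ into two groups whose numbers of parts differ by at most one. Each group has sum at most $v(\gamma_j)+1\le M+1$, and Lemma 4.1(i) applies.

If $M\ge D$, use one group for each hook. A non-hook has $s(\gamma_j)\le kD/4$, by (a), or by (b) and $s(\gamma_j)\le2M$. Give each of its nontrivial parts greater than $D/4$ a group of its own. Pack the others successively, closing a group as soon as its sum exceeds $D/4$. All groups but at most one have sum greater than $D/4$, so there are at most $k$ of them. Each is a single part or has sum at most $D/2$, and Lemma 4.1(ii) applies. ∎

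## 5. A moment problem in characteristic $p$

Let $r=(r_1,\dots,r_N)$, with $2\le N\le p$, be a vector of nonzero elements of $\mathbb F_p$ with sum zero. Call $r$ *solvable* if there are distinct $a_1,\dots,a_N\in\overline{\mathbb F}_p$ with
$$\sum_i r_ia_i^m=0\qquad(0\le m\le N-2).\tag{3}$$

**Lemma 5.1.** *Suppose the indices cannot be split into three nonempty zero-sum sets. Put*
$$S(r)=\sum_{\{I,J\}}\binom{N-2}{|I|-1}^{-1},$$
*summed over the unordered splittings into two nonempty zero-sum sets. Then $S(r)\le1$, and $r$ is solvable if $S(r)<1$.*

When there are no splittings, this is Henrio's criterion [H], used in [SWZ]. For the analogous count over $\mathbb C$, see [CP].

*Proof.* The system (3) is invariant under translation and scaling. Setting $a_N=0$ gives equations of degrees $1,\dots,N-2$ in $\mathbb P^{N-2}$. By the Vandermonde determinant, solutions with distinct coordinates are isolated and reduced. For the same reason, in any other solution every level set of $i\mapsto a_i$ has zero sum. So there is exactly one further solution for each splitting $\{I,J\}$.

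We compute its multiplicity. Write $a_i=1+x_i$ on $I$ and $a_j=y_j$ on $J$, normalizing one $x_i$ and one $y_j$ to zero. Put $X_m=\sum_I r_ix_i^m$ and $Y_m=\sum_J r_jy_j^m$.

The equations say that $\sum r_iH(a_i)=0$ whenever $\deg H\le N-2$. Since $N-2<p$, Hermite interpolation for $H'$ lets us prescribe the Taylor coefficients of $H$ of orders $1,\dots,|I|-1$ at 1 and of orders $1,\dots,|J|-1$ at 0. So the ideal has generators
$$X_m+\cdots\quad(1\le m<|I|),\qquad Y_m+\cdots\quad(1\le m<|J|),$$
where the omitted terms are linear combinations of the $X_t$ with $t\ge|I|$ and the $Y_t$ with $t\ge|J|$.

Give each $x_i$ weight $|J|$ and each $y_j$ weight $|I|$. The displayed terms are then the initial forms. They vanish simultaneously only at the origin, again by Vandermonde, because $I$ and $J$ are minimal zero-sum sets. By the weighted Bézout formula, the multiplicity is $(|I|-1)!\,(|J|-1)!$.

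Bézout's theorem now shows that the number of solutions with distinct coordinates is $(N-2)!\,(1-S(r))$. ∎

From now on, $|\rho|$ denotes the sum of the parts of a partition $\rho$. We apply the lemma to vectors $(\rho,-\varepsilon)$, where $\rho,\varepsilon$ are partitions with $|\rho|=p+|\varepsilon|$, $|\varepsilon|<p$, and no part equal to $p$.

In a splitting into zero-sum sets, one set has integer sum $p$. Each of the others has integer sum 0 and so contains a negative entry. Hence the hypothesis of Lemma 5.1 holds if $\ell(\varepsilon)\le1$, and $S=0$ if $\varepsilon$ is empty. For $\varepsilon=(E)$ and $L=\ell(\rho)<p$, the sum is
$$S_\rho=\sum_{I:\ \sum_{i\in I}\rho_i=E}\binom{L-1}{|I|}^{-1}.$$

**Lemma 5.2.** *(i) If $\rho$ has a part $B>E$, then $S_\rho<1$ unless $\rho=(B,c^a)$ with $c\mid E$ and $ac>E$.*

*(ii) If all parts of $\rho$ are less than $E$, then one can remove a part to obtain $\rho'$ with $S_{\rho'}<1$.*

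*Proof.* (i) Here $S_\rho$ is the probability that a random ordering of the other $L-1$ parts has an initial segment with sum $E$. Suppose it is 1. Such a segment is proper, since $B\ne p$.

If these parts are not all equal, choose $x$ inside such a segment and $y\ne x$ outside it. List the segment with $x$ last, and insert $y$ just before $x$. The partial sums now skip $E$, a contradiction. So the parts all equal some $c$, and the claim follows.

(ii) We have $|I|\binom{L-2}{|I|-1}^{-1}=(L-1)\binom{L-1}{|I|}^{-1}$. Summing over $I$ and using Lemma 5.1 gives
$$\sum_{i=1}^L S_{\rho\setminus\rho_i}=(L-1)S_\rho\le L-1.$$
So some term is less than 1. ∎

## 6. Attaching $p$ sheets to a cover

**Theorem 6.1.** *Let $p$ be a prime. Let $Y\to\mathbb P^1$ be a possibly disconnected cover of degree $d'<p$, branched at most over $0,1,\infty$. Write its profile over $i\in\{0,1,\infty\}$ as $\kappa_i\sqcup\varepsilon_i$, and call the points corresponding to $\varepsilon_i$ marked.*

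*Let $\rho_i$ be a partition of $p+|\varepsilon_i|$ such that $(\rho_i,-\varepsilon_i)$ is solvable, and put $h_i=\ell(\rho_i)+\ell(\varepsilon_i)-1$. Suppose that*
$$h_0+h_1+h_\infty=p-1-2n,$$
*where the integer $n$ is at least the number of components of $Y$ without marked points. Then the three partitions $\kappa_i\sqcup\rho_i$ of $p+d'$ are realizable.*

*Proof.* We work over $\mathbb C_p$, which is isomorphic to $\mathbb C$ as a field. All radii lie in $|\mathbb C_p^\times|$. Note that $1\le h_i\le p-3$.

**Step 1. A model cover with three hooks.** Put $m=p+n$ and $k_i=n+h_i$. Then $n<k_i<p$ and $\sum k_i=m-1$. Define
$$P_i(x)=\operatorname*{Res}_{t=i}\frac{(t-x)^m\,dt}{t^{k_0+1}(t-1)^{k_1+1}}\in\mathbb Z[x].$$
Then $P_0+P_1+P_\infty=0$, and
$$P_0=\pm\sum_{j\le k_0}\binom mj\binom{k_0+k_1-j}{k_1}(-x)^{m-j}.$$
For $i=0,1$, the polynomial $P_i$ vanishes at $i$ to order $m-k_i=p-h_i$, with first coefficient $\pm\binom m{k_i}$. The polynomial $P_\infty$ has degree $k_\infty$ and leading coefficient $\pm\binom m{k_\infty}$. Each of these three binomial coefficients is divisible by $p$ exactly once.

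Modulo $p$ we have $(t-x)^m=(t^p-x^p)(t-x)^n$. The residue theorem gives
$$P_0\equiv-x^pq,\qquad P_1\equiv(x^p-1)q,\qquad P_\infty\equiv q,$$
where
$$q=\operatorname*{Res}_{t=0}\frac{(t-x)^n\,dt}{t^{k_0+1}(t-1)^{k_1+1}}=\pm\sum_{j\le n}\binom nj\binom{k_0+k_1-j}{k_1}(-x)^{n-j}\in\mathbb F_p[x].$$
Since $k_0+k_1<p$, we have $\deg q=n$ and $q(0)\ne0$. By symmetry, $q(1)\ne0$.

Put $F=-P_0/P_\infty$. Comparing the degree of the Wronskian with its orders at 0 and 1 gives
$$F'=C\,x^{p-h_0-1}(x-1)^{p-h_1-1}/P_\infty^2,$$
and the lowest coefficient at 0 gives $|C|=|p|$. Thus $F$ has degree $m$ and is ramified only at $0,1,\infty$.

Write $F=x^p+pG/P_\infty$ with $G\in\mathbb Z[x]$. Reducing $F'/p$ shows that $x^{p-1}+(\bar G/q)'$ has a pole of order $2\mu$ at a root of $q$ of multiplicity $\mu$. This forces $\mu=1$ and $\bar G\ne0$ there. So $F$ has $n$ integral poles $\xi_1,\dots,\xi_n$, and the points $0,1,\infty,\xi_1,\dots,\xi_n$ lie in distinct residue discs. We call these discs *special*. Outside them, $F(x)$ reduces to $\bar x^p$.

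At $0,1,\infty$ use the coordinates $z=x,\ 1-x,\ 1/x$, and the same coordinates, called $w$, on the target. On $|z|<1$ the map $F$ has the form
$$w=\sum_{j\ge p-h_i}c_jz^j\equiv z^p\pmod p,\qquad c_j\in\mathbb Z_p,\quad |c_{p-h_i}|=|p|.\tag{4}$$
At $\xi_j$ use $z=x-\xi_j$ and the target coordinate $w$ obtained by subtracting $\xi_j^p$. Then
$$w=z^p+pE(z)/z,\tag{5}$$
where $E$ is an integral power series with unit constant term.

**Step 2. New covers of discs around $0,1,\infty$.** Fix $i$ and write $h=h_i$ and $(r_j)=(\rho_i,-\varepsilon_i)$. Lift a solution of (3) to integral elements $a_j\in\mathbb C_p$. Put
$$f(u)=\prod_j(u-a_j)^{r_j}=u^p\Bigl(1+\sum_{t\ge1}b_tu^{-t}\Bigr),$$
the expansion being valid for $|u|>1$. By (3), $f'/f$ reduces to a nonzero constant divided by $\prod(u-\bar a_j)$. Hence $|b_t|<1$ for $t<h$, and $b=b_h$ is a unit. Also, every critical point of $f$ other than the $a_j$ has $|u|>1$.

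Choose $\pi$ with $\pi^h=c_{p-h}/b$. Using (4), put
$$\Phi(u)=\pi^{-p}w(\pi u),\qquad H(u)=u^p+bu^{p-h}.$$
Take $R>1$ close enough to 1 that those other critical points have $|u|>R$, that $|\pi|R^2<1$, and that
$$\|f-H\|\le R^{p-h-1}$$
in the supremum norm on the circle $|u|=R$. From (4) we also get $\|\Phi-H\|\le|\pi|R^{p-h+1}\le R^{p-h-1}$.

*Claim.* Any analytic function $\psi$ on this circle with $\|\psi-H\|\le R^{p-h-1}$ equals $H\circ\varphi$ for an automorphism $\varphi$ of the circle.

Seek $\varphi=u(1+\eta)$ with $\|\eta\|\le1/R$. Subtract $H$ from both sides and divide by $(p-h)bu^{p-h}$. The equation becomes $\eta+\Psi(\eta)=\delta$, with $\|\delta\|\le1/R$. Here $\Psi$ is an integral linear combination of the terms $\eta^j$ for $j\ge2$, the terms $pu^h\eta^j$ for $j\ge1$, and $u^h\eta^p$. Its Lipschitz constant on this ball is at most
$$\max\{R^{-1},\ |p|R^h,\ R^{h-p+1}\}<1.$$
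The contraction principle gives $\eta$. Since $\|\eta\|<1$, the map $\varphi$ is an automorphism. This proves the claim.

Put $\tau_i=|\pi|R$ and $\Delta_i=\{|w|\le\tau_i^p\}$. Let $T_i=\{|f|\le R^p\}$. This is the disc $|u|\le R$ with an open disc removed around each finite pole of $f$, so it is connected. The map $w=\pi^pf$ makes $T_i$ a finite cover of $\Delta_i$, branched only over $w=0$, where it has profile $\rho_i$. Over the boundary circle of $\Delta_i$ it consists of:

* the circle $|u|=R$, which by the claim is isomorphic as a cover to $F$ on $|z|=\tau_i$;
* one Kummer cover $w=\zeta^e$ for each part $e$ of $\varepsilon_i$.

For the second item, note that in the residue disc of a pole $a_j$, the function $f$ is $(u-a_j)^{-e}$ times a unit power series. This unit has an $e$-th root because $p\nmid e$.

**Step 3. Decomposing the model.** At each $\xi=\xi_j$ choose a radius $\tau_\xi$ with $|p|<\tau_\xi^{p+1}<1$, and put $\Delta_\xi=\{|w|\le\tau_\xi^p\}$. Let $V$ be the source line minus the $n+3$ open discs $|z|<\tau_\bullet$. Let $U$ be the target line minus the corresponding open discs $|w|<\tau_\bullet^p$. Both are connected affinoids.

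By (4) and (5), $F$ maps $V$ into $U$, and $|w|=|z|^p$ on the part of $V$ inside each special disc. The removed discs at $0,1,\infty$ map into the corresponding removed discs. At $\xi$, the disc $|z|\le|p|/\tau_\xi^p$ maps isomorphically onto $\{|w|\ge\tau_\xi^p\}\cup\{\infty\}$, and the rest of the removed disc maps into $|w|<\tau_\xi^p$.

Consequently $F^{-1}(U)$ is the disjoint union of $V$ and $n$ copies of $U$. So $V\to U$ is finite étale of degree $p$. Likewise, the annulus
$$A_\xi=\{|p|/\tau_\xi^p\le|z|\le\tau_\xi\}$$
is finite étale of degree $p+1$ over $\Delta_\xi$. Over the boundary it consists of its outer circle, which has degree $p$ and lies in $V$, and its inner circle, which has degree 1.

**Step 4. Patching.** A finite étale Galois cover of a closed disc over $\mathbb C_p$ of degree prime to $p$ is trivial [Be, §6.3]. The monodromy group of $Y$ has order prime to $p$, because $d'<p$. Hence $Y$ is trivial over each $\Delta_\xi$. Over $\Delta_i$ it is a disjoint union of Kummer covers, with degrees the parts of $\kappa_i\sqcup\varepsilon_i$. This follows from the same fact after pulling back by $w=\zeta^{d'!}$ and normalizing.

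Take the following covers, each of degree $p+d'$:

* over $U$, the disjoint union of $V$ and $Y|_U$;
* over $\Delta_i$, the disjoint union of $T_i$ and the discs of $Y$ at its unmarked points;
* over $\Delta_\xi$, the disjoint union of $A_\xi$ and all but one of the sheets of $Y$.

By the hypothesis on $n$, we can choose the omitted sheets so that every component of $Y$ without marked points loses at least one.

By Steps 2 and 3, these covers are isomorphic over the boundary circles. The outer circles of $T_i$ and $A_\xi$ are matched with $V$. Their other circles are matched with the boundaries of the omitted discs of $Y$. Rigid patching and GAGA [FP] give a smooth projective cover of $\mathbb P^1$. It is branched only over $0,1,\infty$, with profiles $\kappa_i\sqcup\rho_i$.

The connected pieces $T_i$ and $A_\xi$ all meet $V$. Each component of $Y$ stays connected when the interiors of its omitted discs are removed, and it meets one of these pieces. So the cover is connected. ∎

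## 7. Proofs of Theorems B and C

Merging by Lemma 2.1 preserves the genus, and it preserves the hypothesis of Theorem B. That hypothesis also excludes $(2,\dots,2)$. By Lemmas 2.1 and 2.2, it therefore suffices to prove both theorems for three nontrivial partitions $\lambda_0,\lambda_1,\lambda_\infty$. Their lengths $\ell_i$ satisfy
$$\ell_0+\ell_1+\ell_\infty=d+2-2g.$$
Throughout, $d'=d-p$.

### Proof of Theorem B

Suppose one partition is a hook. If $g\ge1$, use (K2). If $g=0$, the other two partitions are not both $(d)$. So one of them has a part 1, and (K1) applies.

Otherwise let $Y$ consist of $d'$ copies of $\mathbb P^1$, with no marked points. Obtain $\rho_i$ by removing $d'$ parts 1 from $\lambda_i$. This partition of $p$ has at least two parts, so it is solvable by Lemma 5.1. Theorem 6.1 applies with $n=g+d'$. ∎

### Cutting a partition

Assume $d/2<p<3d/5$ and $d'>33$. Put $\theta=d'/d$, so that $2/5<\theta<1/2$.

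A *cut* of a partition $\lambda$ of $d$ is a decomposition $\lambda=\kappa\sqcup\rho$, together with a partition $\varepsilon$ of $d'-|\kappa|$ into one or two parts, such that $(\rho,-\varepsilon)$ is solvable. Its *length* is $\ell(\kappa)+\ell(\varepsilon)$.

**Lemma 7.1.** *Let $\lambda$ be a non-hook of length $\ell$.*

*(i) If $\ell\le4$ and $p$ is not a subsum of $\lambda$, then there are cuts of lengths 1 and 2.*

*(ii) If $p$ is not a part of $\lambda$, then there is a cut of every length $j$ with $2\le j\le\lceil\theta\ell\rceil$ and $\ell-j+4\le p$.*

*Proof.* (i) Take $\kappa$ empty. Take $\varepsilon=(d')$, or take $\varepsilon=(e,d'-e)$ with neither entry a subsum of $\lambda$. The latter excludes at most 32 values of $e$. Since $d'$ is not a subsum either, there is no zero-sum splitting.

(ii) Every vector used below has at most $\ell-j+4\le p$ entries. Let $\kappa$ consist of the $j-1$ smallest parts and $\rho$ of the others. Since $j-1<\theta\ell$, we have $E=d'-|\kappa|>0$. Let $B$ be the largest part.

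If $B\le E$, move one part from $\kappa$ to $\rho$. Lemma 5.2(ii) then selects a part to move back, giving a cut of length $j$.

If $B>E$, then Lemma 5.2(i) gives the cut, unless $\rho=(B,c^a)$ with $c\mid E$ and $ac>E$. In that case $a\ge2$. If $\kappa$ has a part $x<c$, exchange it with a copy of $c$. This changes $E$ to $E-c+x>0$, and Lemma 5.2(i) now applies.

There remains $\lambda=(B,c^{\ell-1})$, where $c\ge2$ because $\lambda$ is not a hook.

* Suppose $B\le E+c$. Exchange $B$ with a copy of $c$ in $\kappa$. Now $\rho=(c^{a+1})$ has sum $p+E'$ with $0\le E'<c$. Since $p$ is prime, $E'\ne0$. So $S_\rho=0$.
* Suppose $B>E+c$. Move one $c$ from $\kappa$ to $\rho$, and take $\varepsilon=(1,E+c-1)$. The length is still $j$. A nonempty set with integer sum 0 must consist of both negative entries and $b=E/c+1$ copies of $c$, where $b\le a$. So Lemma 5.1 applies, with
$$S=\binom{a+1}{b}\Big/\binom{a+2}{b+1}=\frac{b+1}{a+2}<1.\qquad∎$$

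### Proof of Theorem C

Let $\mathcal P_0=\{p+1: p\text{ an odd prime}\}$. For $k=1,2,3$, let $\mathcal P_k$ be the set of $d$ for which there are at least 50 primes $p\in(d/2,3d/5)$ with $d-p\in\mathcal P_{k-1}$. The existence of 50 primes in this interval forces $d>900$, and hence $d'>360$.

**Proposition 7.2.** *Every three-partition datum of degree $d\in\mathcal P_k$ and genus $g\ge5k+5$ is realizable. For $k=0$, genus $g\ge2$ suffices.*

*Proof.* By (K2) we may assume that no $\lambda_i$ is a hook.

Let $k=0$, and take $Y=\mathbb P^1$. If $\lambda_i$ has a part 1, take $\kappa_i=(1)$ and $\varepsilon_i$ empty. Otherwise take $\kappa_i$ empty and $\varepsilon_i=(1)$. In both cases $(\rho_i,-\varepsilon_i)$ has at most $p$ entries and no zero-sum splitting. If there are $t\le3$ marked points, then $n=g-t+1$. So Theorem 6.1 applies for $g\ge2$.

Let $k\ge1$. Among the 50 primes, choose $p$ so that it is not a part of any $\lambda_i$ and not a subsum of any $\lambda_i$ with $\ell_i\le4$. This excludes at most 48 primes. Put
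$$J_i=\{1,2\}\ \text{ if }\ell_i\le4,\qquad J_i=\{2,\dots,\lceil\theta\ell_i\rceil\}\ \text{ if }\ell_i\ge5.$$
Each $J_i$ contains 2, has at least two elements, and has maximum at least $\theta\ell_i$. So $J=J_0+J_1+J_\infty$ is an interval of at least two integers, with $\min J\le6$ and
$$\max J\ge\theta(d+2-2g)>d'-g+1.$$
Since $g\ge10$, this gives $\max J\ge d'+12-2g$.

Let $L$ be the least element of $J$ with $L\ge d'+12-2g$ and $L\equiv d'\pmod2$. Either $L=d'+12-2g$ or $L\le7$. Define $g'$ by $L=d'+2-2g'$. Then
$$5k\le\min\{g-5,\ (d'-5)/2\}\le g'\le g-5.$$

Write $L=\sum j_i$ with $j_i\in J_i$. The nonnegative integers $\ell_i-j_i$ have sum $p-2(g-g')\le p-10$. So Lemma 7.1 provides cuts of lengths $j_i$.

The partitions $\kappa_i\sqcup\varepsilon_i$ form a datum of degree $d'\in\mathcal P_{k-1}$ and genus $g'\ge5k$. By induction it is realized by a connected cover $Y$. The number $t=\sum\ell(\varepsilon_i)$ of marked points lies between 3 and 6, and
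$$\sum h_i=\sum(\ell_i-j_i)+2t-3=p-1-2(g-g'-t+1).$$
Hence $n=g-g'-t+1\ge0$, and Theorem 6.1 realizes the original datum. ∎

Finally, we use Vinogradov's three-primes theorem with localized variables, a special case of [GT]. For large odd $N$, it gives $\gg N^2/\log^3N$ representations $N=p_1+p_2+p_3$ in primes with
$$0.54<p_1/N<0.56,\qquad 0.24<p_2/N<0.26.$$

Let $d$ be large and even, and take $N=d-1$. In each such representation, both $p_1/d$ and $p_2/(d-p_1)$ lie in $(1/2,3/5)$, and $d-p_1-p_2=p_3+1\in\mathcal P_0$. At least 50 values of $p_1$ occur in at least 50 representations each, since otherwise there would be at most $100d$ representations. Thus $d\in\mathcal P_2$.

By the prime number theorem, every large odd $d$ then lies in $\mathcal P_3$. Proposition 7.2 gives the bounds 15 and 20 of Theorem C. ∎
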